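# The Richert–Ford bound for the Hurwitz zeta function with B = 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $|\zeta(\sigma+it,u)-u^{-\sigma-it}|\le A\,t^{B(1-\sigma)^{3/2}}\log^{2/3}t$, uniformly for $0<u\le1$, with $B=1/2$ and an absolute constant $A$. We also obtain the explicit pair $A=70$, $B=2.5$. The best previous value was $B=4.43795$. The proof uses a new form of Vinogradov's mean value theorem, uniform in the degree, and a new way of applying it.

## 1. Introduction

Put
$$Z(\sigma,t)=\sup_{0<u\le1}\left|\zeta(\sigma+it,u)-u^{-\sigma-it}\right|.$$
Letting $u\to0$ shows that $|\zeta(\sigma+it)|\le Z(\sigma,t)$. We study the inequality
$$Z(\sigma,t)\le A\,t^{B(1-\sigma)^{3/2}}\log^{2/3}t\qquad(t\ge3,\ \tfrac12\le\sigma\le1).\tag{1}$$
It rests on estimates for
$$S(N,t)=\sup_{0<u\le1}\ \max_{N<N'\le2N}\Big|\sum_{N<n\le N'}(n+u)^{-it}\Big|.$$
Throughout, $N\ge2$ is an integer, $\lambda=\log t/\log N$, and $e(x)=e^{2\pi ix}$.

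### Previous results

Ford [6] proved (1) with $(A,B)=(76.2,\,4.45)$. He identified $B=\sqrt2$ as the limit of his method, even given optimal mean value estimates. The best result I know is Bellotti's [2]:
$$(A,B)=(70.6995,\ 4.43795),\qquad S(N,t)\le8.7979\,N^{1-1/(132.94357\lambda^2)}\quad(N\le t).$$

Using the main conjecture in Vinogradov's mean value theorem [3, 16], Heath-Brown [8] proved $\zeta(\sigma+it)\ll_\varepsilon t^{B(1-\sigma)^{3/2}+\varepsilon}$ with $B=8\sqrt{15}/63=0.4918\ldots$. See [13, 14] for later exponent pairs. Because of the factor $t^\varepsilon$, such bounds do not give (1). The obstacle is the dependence of the mean value theorem on the degree. The explicit versions in [9, 11] have constants too large for this purpose.

OpenAI [10] has recently announced that Dirichlet $L$-functions have no zeros with real part greater than $7/8$. For $\zeta(s)$ itself, and for each fixed rational $u$, this gives asymptotically stronger bounds near $\sigma=1$ than (1). It also supersedes the application of (1) to zero-free regions. It does not yield (1), which is uniform in the real parameter $u$ and concerns functions with no Euler product. We do not use [10].

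### New results

**Theorem 1.**

(a) Inequality (1) holds with $A=70$ and $B=2.5$.

(b) For every $B>8\sqrt{15}/63$, and in particular for $B=1/2$, it holds with some $A=A(B)$.

(c) For every $B>\sqrt2/3=0.4714\ldots$ there are $\sigma_0<1$ and $t_0$ such that it holds with $A=4$ for $\sigma_0\le\sigma\le1$ and $t\ge t_0$.

By (c), any bound $Z(\sigma,t)\ll_\varepsilon t^{B_0(1-\sigma)^{3/2}+\varepsilon}$ on $[\frac12,1]$ now implies (1) for every $B>\max(B_0,\sqrt2/3)$.

**Theorem 2.**

(a) For $N\le t$ we have $S(N,t)\le12\,N^{1-1/(42\lambda^2)}$.

(b) For every $D>3/2$ there is $\lambda_0$ such that $S(N,t)\le2N^{1-1/(D\lambda^2)}$ whenever $\lambda\ge\lambda_0$.

Part (a) is stronger than Bellotti's bound whenever the latter is nontrivial.

Let $J_{s,k}(P)=\int_{[0,1]^k}|\sum_{1\le x\le P}e(\alpha_1x+\dots+\alpha_kx^k)|^{2s}\,d\alpha$. We consider bounds
$$J_{s,k}(P)\le C\,P^{2s-k(k+1)/2+\Delta}\qquad(P\ge1).\tag{2}$$

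**Theorem 3.** If $0<\varepsilon\le\frac14$, $k\ge8/\varepsilon$ and $s\ge(\frac34+\varepsilon)k^2$, then (2) holds with $\Delta=\varepsilon k^2$ and $C=k^{k^3/\varepsilon}$.

The estimates of [2, 6], which also have $C=k^{O(k^3)}$, need $s$ to be about $\frac12k^2\log(1/\varepsilon)$ for this $\Delta$.

### Sources of the ideas

Section 2 combines three ideas: the broad–narrow dichotomy of Bourgain and Guth [4], pruning as in Guth, Maldague and Wang [7], and graded congruences as in Linnik's lemma and Wooley's multigrade method [15]. Chow and Dietmann [5] use a related iteration on large-value sets in Waring's problem.

Section 3 starts from Vinogradov's original method (see [8] and [12, Ch. 6]), but shifts many copies of the sum at once. It separates the resulting coefficient vectors using an incomplete system of equations, an idea from [6], and the classical device of diminishing ranges.

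### Quoted results

Apart from textbook facts, we use the following.

**(F1)** [6, Theorem 3]. For $k\ge129$ there is an integer $s\le3.23k^2$ for which (2) holds with $C=k^{2.42k^3}$ and $\Delta=k^2/1000$.

**(F2)** [6, Lemma 6.5, with $\omega=1/4$]. Let $k\ge18$ and $1\le n\le k^2$. If (2) holds for $s=nk$ with parameters $C,\Delta$, then it holds for $s=(n+1)k$ with
$$\Delta'=(1-1/k)\Delta,\qquad C'=C\max\{4k^3k!\,(5/4)^{k^2-\Delta},\ (72k^3\log k)^{\Delta}\}.$$
(The conclusion in [6] has the misprint $2nk$ for $2(n+1)k$.)

**(F3)** [6, proof of Lemma 7.3]. For $y\ge0$ we have $\int_0^\infty e^{3y^2w-w^3}dw\le1.0876\,e^{2y^3}$.

**(AR)** [1, main theorem]. Let $d\ge3$, $W=2^d$ and $\lfloor Y\rfloor>d$. If $f^{(d)}$ is continuous and $0<\Lambda_0\le f^{(d)}\le\Lambda_1$ on $(X,X+Y]$, then
$$\Big|\sum_{X<n\le X+Y}e(f(n))\Big|\le11Y\max\Big\{\Big(\frac{\Lambda_1}{\Lambda_0Y}\Big)^{2/W},\Big(\frac{\Lambda_1^2}{\Lambda_0}\Big)^{1/(W-2)},(\Lambda_0Y^d)^{-2/W}\Big\}.$$

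**(HB)** [8, Theorem 4, applied to $-\frac t{2\pi}\log(x+u)$]. For $\lambda\ge2$ we have $S(N,t)\ll_\varepsilon N^{1-49/(80\lambda^2)+\varepsilon}$.

Theorems 2(b) and 3 use none of these.

## 2. The mean value theorem

**Proposition 4.** Let $p>k\ge2$ with $p$ prime, and let $1\le P\le p^L$ with $L$ an integer. If $(p/k)^{2s}\ge p^{3k(k-1)/2}$, then
$$J_{s,k}(P)\le2^{2sL}\,p^{k^3/3}\,p^{L(2s-k(k+1)/2+4k)}.$$

*Proof.* We work on the torus of real polynomials $\alpha$ of degree at most $k$, modulo those with integer coefficients, with its Haar probability measure. A *class of level $\nu$* is a residue class $I$ modulo $p^\nu$. Its *children* are the $p$ classes of level $\nu+1$ inside it. Put
$$f_I(\alpha)=\sum_{n\in I,\ 1\le n\le P}e(\alpha(n)),$$
so that $J_{s,k}(P)=\int|f_{\mathbb Z}|^{2s}$.

Call a function $g$ *$I$-adapted* if $g(\alpha+\beta)=c\,g(\alpha)$ whenever $e(\beta(n))$ takes a constant value $c$ on $I$. The function $f_I$ is $I$-adapted. If $J\subset I$, every $J$-adapted function is $I$-adapted. Sums of $I$-adapted functions are $I$-adapted, and so is the product of an $I$-adapted $g$ with any function of $|g|$.

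**Step 1: a decomposition.** Label each level $0,\dots,L-1$ either *broad* or *narrow*. For each labelling, define functions $g_I$ and numbers $A_\nu$ as follows. At levels $\nu\ge L$ put $g_I=f_I$ and $A_\nu=1$. For $I$ of level $\nu<L$, let $G_I$ be the sum of $g_J$ over the children $J$ of $I$, and put
$$\begin{aligned}
g_I&=G_I\,\mathbf 1_{|G_I|\le kA_{\nu+1}},&A_\nu&=kA_{\nu+1}&&\text{if $\nu$ is narrow},\\
g_I&=G_I\,\mathbf 1_{|G_I|>kA_{\nu+1}},&A_\nu&=pA_{\nu+1}&&\text{if $\nu$ is broad}.
\end{aligned}$$
At every level $\nu\ge0$, the function $g_I$ is $I$-adapted and
$$|g_I|\le A_\nu,\qquad|g_I|\le\Big|\sum_{J\text{ child of }I}g_J\Big|.\tag{3}$$
By downward induction on $\nu$, summing $g_I$ over the labellings of the levels $\nu,\dots,L-1$ gives $f_I$. Thus $f_{\mathbb Z}$ is the sum of the $2^L$ functions $g_{\mathbb Z}$.

Fix a labelling. Let $U_I=\{g_I\ne0\}$, and let $V_\nu$ be the sum of the measures $|U_I|$ over the classes of level $\nu$. Then $V_\nu\le V_{\nu+1}$ and $V_L\le p^L$.

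**Step 2: orthogonality.** Let $J_0,\dots,J_{k-1}$ be distinct children of a class of level $\nu$. We claim that
$$\int_{U_{J_0}}\prod_{i=1}^{k-1}|g_{J_i}|^2\le|U_{J_0}|\prod_{j=2}^kp^{j-1}A_{\nu+j}^2.\tag{4}$$
Let $W_{i,j}=\sum_K|g_K|^2$, summed over the classes $K\subset J_i$ of level $\nu+j$. Then $W_{i,1}=|g_{J_i}|^2$ and $W_{i,j}\le p^{j-1}A_{\nu+j}^2$. It suffices to prove
$$\int_{U_{J_0}}\prod_{i=1}^{k-j}W_{i,j}\le\int_{U_{J_0}}\prod_{i=1}^{k-j}W_{i,j+1}\qquad(1\le j\le k-1).\tag{5}$$
Indeed, (4) follows by applying (5) for $j=1,\dots,k-1$ in turn, each time bounding the last factor on the right by $p^jA_{\nu+j+1}^2$.

To prove (5), fix $\xi\in J_0$ and use the coordinate $Y=(X-\xi)/p^\nu$. Fix classes $K_i\subset J_i$ of level $\nu+j$ for $1\le i\le k-j$, given by $Y\equiv\eta_i\pmod{p^j}$. The $\eta_i$ are distinct and nonzero modulo $p$. The children $K_{i,z}$ of $K_i$ are given by $Y\equiv\eta_i+p^jz\pmod{p^{j+1}}$, where $z$ runs modulo $p$.

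Let $c_1,\dots,c_{k-j}$ be any residues modulo $p$. By Vandermonde's determinant and $p>k$, there is an integer polynomial $Q(Y)=\sum_{l=j+1}^kq_lY^l$ with $Q'(\eta_i)\equiv c_i\pmod p$ for all $i$. Put $\beta(X)=Q(Y)/p^{j+1}$. Modulo 1, this polynomial vanishes on $J_0$, and on $K_{i,z}$ it equals $Q(\eta_i)/p^{j+1}+c_iz/p$. Translation by $\beta$ therefore preserves $U_{J_0}$ and gives
$$\int_{U_{J_0}}\prod_i\Big|\sum_zg_{K_{i,z}}\Big|^2=\int_{U_{J_0}}\prod_i\Big|\sum_ze(c_iz/p)\,g_{K_{i,z}}\Big|^2.$$
Averaging over the $c_i$ and using (3), we obtain
$$\int_{U_{J_0}}\prod_i|g_{K_i}|^2\le\int_{U_{J_0}}\prod_i\sum_z|g_{K_{i,z}}|^2.$$
Summing over the $K_i$ proves (5).

**Step 3: iteration.** Let $I$ have broad level $\nu$. At each point of $U_I$, at least $k$ children $J$ satisfy $|g_J|>A_{\nu+1}/p$, since otherwise $|G_I|\le(k-1)A_{\nu+1}+A_{\nu+1}$. Hence
$$\mathbf 1_{U_I}\le\sum_{J_0,\dots,J_{k-1}\text{ distinct}}\mathbf 1_{U_{J_0}}\prod_{i=1}^{k-1}\frac{p^2|g_{J_i}|^2}{A_{\nu+1}^2}.$$
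Integrate, apply (4) and sum over $I$. This gives
$$V_\nu\le V_{\nu+1}\,p^{3(k-1)}\prod_{j=2}^k\frac{p^{j-1}A_{\nu+j}^2}{A_{\nu+1}^2}
=V_{\nu+1}\,p^{3(k-1)}\prod_{i=1}^{k-1}\Big(\frac{pA_{\nu+i+1}^2}{A_{\nu+i}^2}\Big)^{k-i}.$$
The last bracket equals $p^{-1}$ if $\nu+i$ is broad, and is at most $p$ otherwise.

Let $n$ be the number of narrow levels, and let $T=k(k-1)/2$. For each $i$, at most $n+i$ broad levels $\nu$ have $\nu+i$ narrow or $\nu+i\ge L$. Using $V_\nu\le V_{\nu+1}$ at the narrow levels, we get $V_0\le p^E$, where
$$\begin{aligned}
E&=L+3(k-1)L-T(L-n)+2\sum_{i=1}^{k-1}(k-i)(n+i)\\
&\le L\big(4k-\tfrac12k(k+1)\big)+3Tn+k^3/3.
\end{aligned}$$
Also $A_0=p^L(k/p)^n$, so the hypothesis gives $A_0^{2s}\le p^{2sL-3Tn}$. Therefore
$$\int|g_{\mathbb Z}|^{2s}\le A_0^{2s}V_0\le p^{k^3/3}p^{L(2s-k(k+1)/2+4k)}.$$
Minkowski's inequality over the $2^L$ labellings completes the proof. ∎

*Proof of Theorem 3.* Since $J_{s+1,k}(P)\le P^2J_{s,k}(P)$, we may take $s=\lceil(\frac34+\varepsilon)k^2\rceil\le k^2$. Choose a prime $p$ with $k^{1/\varepsilon}\le p\le k^{2/\varepsilon}$, and choose $L$ with $P\le p^L\le pP$. Then $p/k\ge p^{1-\varepsilon}$ and $2s(1-\varepsilon)\ge\frac32k^2$, so Proposition 4 applies.

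As $k\ge8/\varepsilon\ge32$, we have $2^{2s}\le p^{\varepsilon k^2/2}$ and $4k\le\varepsilon k^2/2$. Hence
$$J_{s,k}(P)\le p^{k^3/3}(pP)^{2s-k(k+1)/2+\varepsilon k^2}.$$
The total power of $p$ is at most $p^{k^3/3+2k^2}\le p^{k^3/2}\le k^{k^3/\varepsilon}$. ∎

## 3. From mean values to zeta sums

The next proposition keeps nearly all of the saving $N^{-1/(2s)}$ of Vinogradov's original method. It divides both $\Delta$ and $\log C$ by a number $r$, which may have order $\lambda^2$.

**Proposition 5.** Suppose that $N\le t$, $0<\delta<1$ and $S(N,t)\ge\delta N$. Let $h=\lceil\lambda\rceil$. Let $m,R\ge1$, $v\ge0$ and $k\ge h+m+v$ be integers, and let $y\ge0$. Put
$$d=m+v,\qquad r=mR,\qquad\mu=1-\frac{\lambda+0.02}{k+1}.$$
Assume that

- (i) $1.1(R-1)\le yv$ and $\mu+y\le0.9$;
- (ii) $(1-\mu)(k+2-h-d)\ge1.1+y(d-1)$;
- (iii) $\max\{(201r/\delta)^k,\ (100/\delta)^r\}\le N^{0.02}$.

If (2) holds with $\Delta\ge0$, then
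$$2s\log\frac1{0.96\,\delta}\ge a\log N-b,\tag{6}$$
where
$$a=1-\frac y2-\frac{0.06}k-\frac{\mu\Delta}r,\qquad b=\frac{\log((5s)^kC)}r.$$

*Proof.* Put $H=\lfloor N^\mu\rfloor\ge N^\mu/2$ and $M=\lceil200r/\delta\rceil$. By (iii), $M^k\le N^{0.02}$. Let $L$ be the largest integer with $M^L\le N/M$.

If $R>1$, let $w$ be the least integer with $M^{wv}\ge N^{1.04}$; then $M^{wv}\le N^{1.06}$. If $R=1$, put $w=1$. In either case $M^{w(R-1)}\le N^y$. For $0\le\nu<R$ put $\ell_\nu=M^{L-1-w\nu}$. Then
$$\ell_\nu\ge NM^{-3-w\nu}\ge N^{1-y}M^{-3},\qquad H/\ell_\nu\le N^{-0.1}M^3\le M^{-2}.\tag{7}$$

**Step 1: choosing $r$ intervals.** By compactness there are $u\in[0,1]$ and $|\omega|=1$ such that $F(n)=\omega(n+u)^{-it}$ has sum at least $\delta N$ over some interval of integers in $(N,2N]$. The *mean* of an interval will be the average of $\operatorname{Re}F$ over it.

Discard fewer than $M^L\le\delta N/200$ terms and cut the rest into intervals of length $M^L$. One of these, $K_0$, has mean at least $0.995\delta$.

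Put $\eta=\delta/(50R)$. Suppose that $K_\nu$ has length $M\ell_\nu$ and mean at least $\theta=0.995\delta-\nu\eta$. Cut it into $M$ equal parts. At least $\eta M\ge4m$ parts have mean at least $\theta-\eta$, for otherwise the mean of $K_\nu$ would be less than $\eta+(\theta-\eta)$. Choose $m+1$ of these parts, no two adjacent. The leftmost $m$ form *block $\nu$*. If $\nu<R-1$, cut the rightmost one into intervals of length $M\ell_{\nu+1}$, and let $K_{\nu+1}$ be one of greatest mean.

The $R$ blocks consist of disjoint intervals $I_1,\dots,I_r$, each of mean at least $0.975\delta$. By (7), the set $\Omega=I_1\times\dots\times I_r$ satisfies
$$|\Omega|\ge\big(NM^{-3-w(R-1)/2}\big)^r\ge N^{r(1-y/2-0.06/k)}.\tag{8}$$

**Step 2: large Weyl sums.** For $\mathbf n\in\Omega$ and $1\le j\le k$ put
$$\alpha_j(\mathbf n)=\frac{(-1)^jt}{2\pi j}\sum_{i=1}^r(n_i+u)^{-j},$$
and let $f(\alpha)=\sum_{x=1}^He(\alpha_1x+\dots+\alpha_kx^k)$.

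Let $\phi_i(x)=|I_i|^{-1}\sum_{n\in I_i}F(n+x)$. Then $|\phi_i(0)|\ge0.975\delta$. For $1\le x\le H$, (7) gives
$$|\phi_i(x)/\phi_i(0)-1|\le\frac2{0.975\,\delta M^2}\le\frac{10^{-4}}r.$$
Hence
$$\Big|\frac1{H|\Omega|}\sum_{\mathbf n\in\Omega}\sum_{x=1}^H\prod_iF(n_i+x)\Big|=\Big|\frac1H\sum_{x=1}^H\prod_i\phi_i(x)\Big|\ge(0.97\delta)^r.$$
By Taylor's theorem, $\prod_iF(n_i+x)$ differs from $e(\sum_j\alpha_j(\mathbf n)x^j)\prod_iF(n_i)$ by at most
$$rt(H/N)^{k+1}\le rN^{-0.02}\le r(0.01\delta)^r.$$
Since $0.97^r\ge0.96^r+r\,0.01^r$, we conclude that
$$\frac1{|\Omega|}\sum_{\mathbf n\in\Omega}|f(\alpha(\mathbf n))|\ge H(0.96\delta)^r.\tag{9}$$

**Step 3: separation.** Put $g=h+d-1\le k-1$. We claim that for distinct $\mathbf n,\mathbf n'\in\Omega$ there is $j\in[h,g]$ with
$$\|\alpha_j(\mathbf n)-\alpha_j(\mathbf n')\|\ge H^{-j},\tag{10}$$
where $\|\cdot\|$ is the distance to the nearest integer. Write
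$$E_j=\sum_{i=1}^r\int_{n_i'+u}^{n_i+u}z^{-j-1}\,dz,$$
so that $|\alpha_j(\mathbf n)-\alpha_j(\mathbf n')|=t|E_j|/(2\pi)$. The ranges of integration have total length at most $N$, so this difference is at most $1/(2\pi)$ for $j\ge h$. If the claim fails, we therefore have $|E_j|<2\pi/(tH^j)$ for all $j\in[h,g]$.

Let $\nu$ be the first block in which $\mathbf n$ and $\mathbf n'$ differ, and let $\ell=\ell_\nu$. In the rest of this step, regard all intervals as real intervals translated by $u$. Give each interval $I_i$ of block $\nu$ the sign of $n_i-n_i'$, taking $+$ if they are equal.

We build a polynomial $Q(z)=\sum_lq_lz^l$ of degree $d-1$ with leading coefficient $\pm1$. Put a simple root at the midpoint of each gap between consecutive intervals of the block that have opposite signs. Put the remaining roots, of which there are at least $v$, at one point of the rightmost chosen part of $K_\nu$. If $\nu<R-1$, take this point in $K_{\nu+1}$. Choose the leading sign so that $Q$ has the assigned sign on every interval of the block.

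On these intervals $|Q|\ge(\ell/2)^{d-1}$. On $K_{\nu+1}$ we have $|Q|\le(M\ell)^{d-1}M^{-wv}$. Consider
$$\Sigma=\sum_{i=1}^r\int_{n_i'+u}^{n_i+u}Q(z)z^{-g-1}\,dz=\sum_{l=0}^{d-1}q_lE_{g-l}.$$
Earlier blocks contribute nothing. The terms from block $\nu$ are nonnegative, and one of them is at least $\Sigma_0=(\ell/2)^{d-1}(3N)^{-g-1}$. Later blocks, if there are any, lie in $K_{\nu+1}$. Their total contribution has modulus at most
$$\Sigma_0\,N(2M)^{d-1}3^{g+1}M^{-wv}\le\tfrac12\Sigma_0\,NM^{2k}M^{-wv}\le\tfrac12\Sigma_0.$$
Thus $\Sigma\ge\Sigma_0/2$. On the other hand, all roots of $Q$ lie in $[0,3N]$, so
$$\Sigma\le\frac{2\pi}{tH^g}\sum_l|q_l|H^l\le\frac{2\pi(4N)^{d-1}}{tH^g}.$$
These two bounds give $tH^g\le4\pi(3N)^{g+1}(8N/\ell)^{d-1}$. By (7),
$$N^{\lambda-(1-\mu)g-1-y(d-1)}\le4\pi\,2^g3^{g+1}(8M^3)^{d-1}<M^{4k}\le N^{0.08}.$$
The exponent on the left equals $(1-\mu)(k+2-h-d)-1.02-y(d-1)$, which is at least $0.08$ by (ii). This contradiction proves (10).

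**Step 4: the large sieve.** Let $\mathcal B$ be the box $|\beta_j|\le1/(4sH^j)$, $1\le j\le k$. The frequencies of $f^s$ lie in $\prod_j[0,sH^j]$. At these frequencies, the Fourier coefficients of $|\mathcal B|^{-1}\mathbf 1_{\mathcal B}$ are at least $(2/\pi)^k$. Hence $f^s=|\mathcal B|^{-1}\mathbf 1_{\mathcal B}*G$ for some $G$ with $\int|G|^2\le(\pi/2)^{2k}J_{s,k}(H)$.

By Cauchy–Schwarz, $|f(\alpha)|^{2s}\le|\mathcal B|^{-1}\int_{\alpha+\mathcal B}|G|^2$. The boxes $\alpha(\mathbf n)+\mathcal B$ are disjoint modulo 1 by (10). Therefore
$$\sum_{\mathbf n\in\Omega}|f(\alpha(\mathbf n))|^{2s}\le(5s)^kH^{k(k+1)/2}J_{s,k}(H)\le(5s)^kCH^{2s+\Delta}.$$
With (9) and Hölder's inequality, this gives $(0.96\delta)^{2rs}|\Omega|\le(5s)^kCN^{\mu\Delta}$. Now (6) follows from (8). ∎

## 4. Proof of Theorem 2

### Part (b)

Suppose the bound fails, and put $\delta=2N^{-1/(D\lambda^2)}$. Since $S(N,t)\le N$, we have $\delta<1$, and so $\log N>D\lambda^2\log2>\lambda^2$.

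Fix a small $\gamma>0$, and take
$$k=\lceil(1+4\gamma)\lambda\rceil,\qquad m=v=\lfloor\gamma\lambda\rfloor,\qquad R=\lfloor\gamma m/3\rfloor,\qquad y=\gamma/2.$$
As $\lambda\to\infty$ we have $\mu\to4\gamma/(1+4\gamma)$ and $r\sim\gamma^3\lambda^2/3$. The hypotheses of Proposition 5 hold for large $\lambda$:

- Condition (i) is immediate.
- The two sides of (ii) are asymptotic to $2\gamma\lambda/(1+4\gamma)$ and $\gamma^2\lambda$.
- For (iii), both $1$ and $\log(1/\delta)$ are at most $\lambda^{-2}\log N$. Hence $k\log(201r/\delta)=o(\log N)$ and $r\log(100/\delta)\le2\gamma^3\log N$.

Use Theorem 3 with $\varepsilon=\gamma^3$ and $s=\lceil(\frac34+\varepsilon)k^2\rceil$. For large $\lambda$,
$$2s=(\tfrac32+O(\gamma))\lambda^2,\qquad a=1-O(\gamma),\qquad b=O_\gamma(\lambda\log\lambda)=o(\log N).$$
All these estimates are uniform in $N$. Since $0.96\delta\ge N^{-1/(D\lambda^2)}$, inequality (6) gives
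$$(\tfrac32+O(\gamma))/D\ge1-O(\gamma)-o(1).$$
This is false if $\gamma$ is small enough and $\lambda$ is large enough in terms of $D$. ∎

### Part (a)

Suppose the bound fails. Put $X=\lambda^{-2}\log N$ and $\delta=12e^{-X/42}$. Then $\delta<1$, so $X>42\log12>104$.

**The range $1\le\lambda\le11$.** Let $d=\lfloor\lambda\rfloor+2$. A sum that violates the bound has length $Y>\delta N>d$. Apply (AR) to $\pm\frac t{2\pi}\log(x+u)$, with
$$\Lambda_1=\frac{(d-1)!}{2\pi}N^{\lambda-d},\qquad\Lambda_0=3^{-d}\Lambda_1.$$
The bound in (AR) increases with $Y$, so we may replace $Y$ by $N$. We have $1<d-\lambda\le2$ and $2\pi3^d(d-1)!\le e^{d^2}\le e^{9\lambda^2}\le N^{0.1}$. Hence each term in the maximum is at most $N^{-\kappa}$, where
$$\kappa=0.9(d-\lambda)2^{-d}\ge0.9\cdot2^{-\lambda-1}\ge\frac1{38\lambda^2}.$$
Here we used $x2^{-x}\ge\frac12$ on $[1,2]$ and $2^{\lambda+1}\le34\lambda^2$ on $[1,11]$. The sum is therefore at most $11N^{1-1/(38\lambda^2)}$, a contradiction.

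**Reduction for $\lambda>11$.** We apply Proposition 5 with parameters satisfying $k\le2\lambda+2$ and $r\le\lambda^2/17$. Then (iii) holds, because
$$k\log\frac{201r}\delta\le X(2\lambda+2)\Big(\frac{\log\lambda}{52}+\frac1{42}\Big)\le\frac{X\lambda^2}{50},\qquad r\log\frac{100}\delta\le\frac{\lambda^2}{17}\Big(3+\frac X{42}\Big)\le\frac{X\lambda^2}{50}.$$
It suffices to arrange that
$$2s\le42a\lambda^2\qquad\text{and}\qquad b\le102a\lambda^2.\tag{11}$$
Indeed, $42\log11.52>102$. So under (11), the left side of (6) is less than $a\lambda^2(X-102)$, while the right side is at least this large.

**The range $12\le h\le64$.** Take $R=1$, $v=y=0$, $m=\lfloor h/2\rfloor$ and $k=h+m$. Then $1-\mu\ge(h-1)/(1.5h+1)>0.55$, so (i) and (ii) hold.

Start from the classical bound $J_{k,k}(P)\le k!P^k$, which has $\Delta=k(k-1)/2$. Iterate (F2) up to $s=nk$, where $n=\lceil k\log(4k)\rceil\le k\log(5k)$. The successive values of $\Delta$ sum to at most $k^3/2$, and $4k^3k!\le k^k$. We obtain (2) with
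$$\Delta=\tfrac12k^2(1-1/k)^n\le k/8,\qquad\log C\le\tfrac12k^3\log(72k^3\log k)+n\big(k^2\log\tfrac54+k\log k\big).$$
Consequently $\log((5s)^kC)\le k^3\psi(k)$, where
$$\psi(k)=\tfrac12\log(72k^3\log k)+\log(5k)\log\tfrac54+\frac{\log(5k)\log k}k+0.04.$$
We also have $\mu\le(m+2)/(k+1)$ and $k^3/m\le6.77h^2$. Hence
$$a\ge1-\frac{0.06}k-\frac{m+2}{8m},\qquad b\le6.77\,h^2\psi(k).$$
The first two terms of $\psi$ increase with $k$ and the third decreases. Bounding each at the appropriate endpoint gives the following table.

| $h$ | $k$ | $h^2/\lambda^2\le$ | $a\ge$ | $\psi\le$ | $b/\lambda^2\le$ | $102a\ge$ |
|---|---|---|---|---|---|---|
| 12–24 | 18–36 | 1.191 | 0.83 | 10.1 | 81.5 | 84.6 |
| 25–64 | 37–96 | 1.086 | 0.85 | 11.7 | 86.1 | 86.7 |

In both rows $2s\le4.5h^2\log480\le34\lambda^2\le42a\lambda^2$. Thus (11) holds.

**The range $h\ge65$.** Take
$$k=2h,\qquad m=v=\lceil0.3h\rceil,\qquad R=\lfloor m/4\rfloor+1,\qquad y=0.275.$$
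Then $\mu\le0.52$, $h^2\le1.04\lambda^2$ and $0.0225h^2\le r\le\lambda^2/17$. Condition (i) holds, and (ii) follows from $0.48\cdot0.4h\ge1.1+0.275(0.6h+1)$. By (F1),
$$a\ge1-0.1375-0.001-\frac{0.52\cdot0.004}{0.0225}>0.76,\qquad2s\le25.84h^2\le27\lambda^2,$$
and
$$b\le\frac{2.43k^3\log k}r\le864h\log(2h)\le65h^2\le68\lambda^2.$$
So (11) holds again. ∎

## 5. Proof of Theorem 1

Let $z=\sigma+it$ and $Y=\lfloor t^2\rfloor$. Euler's summation formula gives
$$\zeta(z,u)-u^{-z}=\sum_{n=1}^Y(n+u)^{-z}+\frac{(Y+\frac12+u)^{1-z}}{z-1}+z\int_{Y+1/2}^\infty\frac{\frac12-\{w\}}{(w+u)^{z+1}}\,dw.$$
The last two terms have total modulus at most 3, and $n=1,2$ contribute at most 2. Split the rest of the sum into ranges $(N,2N]$ with $N$ a power of 2. By partial summation, each range contributes at most $N^{-\sigma}S(N,t)$.

For $N>t$, the derivative of $\frac t{2\pi}\log(x+u)$ is monotonic and lies between $\theta=t/(6\pi N)$ and $\frac12$. The Kusmin–Landau inequality gives $S(N,t)\le\cot(\pi\theta/2)\le12N/t$. These ranges contribute at most $12/(1-2^{-1/2})<41$ in total. Thus
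$$Z(\sigma,t)\le46+\sum_{\substack{N=2^j\\2\le N\le t}}N^{-\sigma}S(N,t).\tag{12}$$

We next follow [6, Lemma 7.3]. Write $x=1-\sigma$ and $B_D=\frac29\sqrt{3D}$. Put
$$w=\frac{\log N}{D^{1/3}\log^{2/3}t},\qquad3y^2=xD^{1/3}\log^{2/3}t\quad(y\ge0).$$
Then $N^{x-1/(D\lambda^2)}=e^{3y^2w-w^3}$. This function is unimodal for $w\ge0$, with maximum $e^{2y^3}=t^{B_Dx^{3/2}}$. Bounding the sum by the maximum plus the integral, and using (F3), we get
$$\sum_{N=2^j\ge2}N^{x-1/(D\lambda^2)}\le t^{B_Dx^{3/2}}\big(1+1.57D^{1/3}\log^{2/3}t\big).\tag{13}$$

**(a)** Since $B_{42}<2.5$, Theorem 2(a), (12) and (13) give
$$Z(\sigma,t)\le t^{2.5x^{3/2}}\big(58+65.5\log^{2/3}t\big).$$
This proves the claim when $\log t\ge50$.

For $\log t<50$, use $S(N,t)\le N$ in (12), together with $x-2.5x^{3/2}\le1/42$. Then
$$Z(\sigma,t)\le46+\frac{t^x\log t}{\log2}\le\Big(46+\frac{e^{50/42}\,50^{1/3}}{\log2}\Big)t^{2.5x^{3/2}}\log^{2/3}t,$$
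and the bracket is less than 64.

**(b)** Write $B=B_D$, so that $D>80/49$. Use Theorem 2(b) for $\lambda\ge\lambda_0$. For $2\le\lambda\le\lambda_0$, use (HB) with $\varepsilon=(49/80-1/D)\lambda_0^{-2}$. Together they give $S(N,t)\ll_DN^{1-1/(D\lambda^2)}$ for all $\lambda\ge2$. By (13), the terms of (12) with $N\le t^{1/2}$ are acceptable.

For $t^{1/2}<N\le t$ we have $S(N,t)\ll t^{1/6}N^{1/2}$. This follows from van der Corput's third derivative test when $N\le t^{2/3}$, and from his second derivative test otherwise [12, Theorems 5.11 and 5.9]. These terms therefore contribute $O(t^{x/2-1/12}\log t)$. Since
$$\frac x2-Bx^{3/2}\le\frac1{54B^2}<\frac1{12},$$
their contribution is $O_B(t^{Bx^{3/2}})$.

**(c)** Choose $D\in(\frac32,2]$ with $B_D\le B$. Let $\lambda_0\ge1$ be as in Theorem 2(b), and put $\sigma_0=1-1/(84\lambda_0^2)$. For $\sigma\ge\sigma_0$, Theorem 2(a) bounds the terms of (12) with $\lambda<\lambda_0$ by a convergent geometric series. Applying Theorem 2(b) and (13) to the other terms gives
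$$Z(\sigma,t)\le t^{Bx^{3/2}}\big(O_B(1)+3.14\cdot2^{1/3}\log^{2/3}t\big).$$
Since $3.14\cdot2^{1/3}<4$, the claim follows for large $t$. ∎
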